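\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\G}{\Gamma}
\newcommand{\gL}{\Lambda}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\AL}{\mathrm{AL}}
\newcommand{\AS}{\mathrm{AS}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\covol}{\mathrm{covol}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title[Asymptotics for arithmetic lattices and surfaces]{Asymptotic Formulae for the Number of Arithmetic Lattices and Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

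\begin{abstract}
We prove asymptotic formulae, with complete asymptotic expansions, for the number of conjugacy classes of arithmetic lattices of covolume at most $x$ in $\PSL_2(\BR)$ and for the number $\AS(g)$ of closed arithmetic surfaces of genus $g$. For example,
$$
\AS(g)\sim\frac{1}{2\pi\sqrt{42}\,g}\Big(\frac{84(g-1)}{e}\Big)^{2g-2}.
$$
These numbers were known up to exponential factors, by work of Belolipetsky, Gelander, Lubotzky and Shalev. Almost all the lattices are conjugate into the $(2,3,7)$ triangle group, and we find the exact exponential rate of the exceptions. We also treat every family of commensurability classes, and surfaces with cusps, uniformly in the genus and the number of cusps.
\end{abstract}

\maketitle

\section{Introduction}

Let $H=\PSL_2(\BR)$. The covolume of a lattice $\G<H$ is the hyperbolic area of $\G\backslash\BH^2$, and we put $\mu(\G)=\covol(\G)/2\pi$. By a theorem of Borel \cite{Bo}, the arithmetic lattices of covolume at most $x$ form a finite number $\AL_H(x)$ of conjugacy classes. In particular there is only a finite number $\AS(g)$ of closed arithmetic surfaces of genus $g$. Surfaces are always oriented, and are counted up to orientation-preserving isometry.

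The growth of counting functions of this kind was studied for locally symmetric manifolds in \cite{BGLM,Ge}. For our group $H$, Belolipetsky, Gelander, Lubotzky and Shalev \cite{BGLS} proved that there are constants $r_1,r_2>0$ with
\begin{equation}\label{eq:old}
(r_1x)^{x/2\pi}\le \AL_H(x)\le (r_2x)^{x/2\pi}\qquad (x\gg0).
\end{equation}
Thus $\log\AL_H(x)\sim\frac1{2\pi}x\log x$, and similarly $\log \AS(g)\sim 2g\log g$. We know of no later improvement of these estimates. Our first result determines $\AL_H(x)$ itself asymptotically. We write $\Delta_q$ for the $(2,3,q)$ triangle group.

\begin{thm}\label{thm:lattices}
Let $n=\lfloor 21x/\pi\rfloor$. As $x\to\infty$,
$$
\AL_H(x)\sim\frac{e^{-1/4}}{2\pi\sqrt{42}\,n}\Big(\frac ne\Big)^{n/42}\exp\big(n^{1/2}+n^{1/3}+n^{1/7}\big),
$$
and the ratio of the two sides has a complete asymptotic expansion in powers of $n^{-1/42}$. The proportion of these classes which are not conjugate into $\Delta_7$ is $(4/7)^{x/2\pi+O(\sqrt x)}$.
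\end{thm}

So \eqref{eq:old} holds if and only if $r_1\le\frac{21}{\pi e}<r_2$, where $\frac{21}{\pi e}=2.459\ldots$. (Section 5.3 of the arXiv version of \cite{BGLS} states that one may take $r_1>6$. That value results from writing $n^n$ in place of $n!$, which does not affect the limits proved there.)

For closed surfaces the exceptions can also be counted asymptotically.

\begin{thm}\label{thm:closed}
As $g\to\infty$,
$$
\AS(g)\sim\frac{1}{2\pi\sqrt{42}\,g}\Big(\frac{84(g-1)}{e}\Big)^{2g-2},
$$
and the ratio of the two sides has a complete asymptotic expansion in powers of $1/g$. The proportion of these surfaces which do not cover the orbifold $\Delta_7\backslash\BH^2$ is asymptotic to $\sqrt{7/2}\,(4/7)^{2g-2}$.
\end{thm}

The next theorem covers all the remaining topological types. Let $\AS(g,s)$ be the number of arithmetic surfaces of genus $g$ with $s$ cusps. Let $T(g,s)$ be the number of rooted triangulations of genus $g$ with $s$ vertices, loops and multiple edges being allowed.

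\begin{thm}\label{thm:cusps}
There is $\gamma>0$ such that, uniformly for all $g\ge0$ and $s\ge1$ with $k=2g-2+s\geq 1$,
$$
\AS(g,s)=\frac{T(g,s)}{6k}\big(1+O(e^{-\gamma k})\big).
$$
All but a proportion $O(e^{-\gamma k})$ of these surfaces cover $\PSL_2(\BZ)\backslash\BH^2$.
\end{thm}

The numbers $T(g,s)$ are given by a recursion of Goulden and Jackson \cite{GJ}, and their growth for every limiting ratio $g/k$ is described in \cite{BL}. For one cusp, formula \eqref{eq:onevertex} below gives $\AS(g,1)\sim (6g-4)!/\big(12^g\,g!\,(3g-2)!\big)$.

Theorem \ref{thm:lattices} comes from a result on arbitrary families. Let $\tau_m(n)$ be the number of solutions of $\sigma^m=1$ in $S_n$. For a lattice $\gL$ of genus $h$, with $s$ cusps and with cone points of orders $m_1,\dots,m_r$, set
$$
F_\gL(n)=\delta\,(n!)^{2h+s-2}\,\tau_{m_1}(n)\cdots\tau_{m_r}(n),
$$
where $\delta=2$ if $s=0$ and all the $m_i$ are odd, and $\delta=1$ otherwise. Commensurability is understood up to conjugacy.

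\begin{thm}\label{thm:family}
Let $\mathcal F$ be a non-empty union of commensurability classes of arithmetic lattices. Let $v$ be the least covolume in $\mathcal F$, and let $\gL_1,\dots,\gL_l$ represent the conjugacy classes in $\mathcal F$ of covolume $v$. Then the number of conjugacy classes in $\mathcal F$ of covolume at most $x$ satisfies
$$
\AL_{\mathcal F}(x)\sim\sum_{i=1}^l F_{\gL_i}\big(\lfloor x/v\rfloor\big).
$$
\end{thm}

For instance, $\mathcal F$ may be a single commensurability class, or all arithmetic lattices with a given field of definition.

We now outline the proofs. A maximal lattice of covolume $y$ has about $(x/ey)^{x/2\pi}$ subgroups of covolume at most $x$. The parameter $y$ is invisible on the scale $x\log x$, but on the exponential scale the smallest $y$ dominates. To make this uniform in $y$, we use the bounds of \cite{BGLS} for large $y$. For the finitely many remaining lattices we use the subgroup growth asymptotics of M\"uller and Schlage-Puchta \cite{MSP}.

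One must then pass from subgroups to conjugacy classes in $H$. In \cite{BGLS}, and later in \cite{LP}, this is done with congruence closures, at the cost of a superpolynomial factor. An asymptotic formula allows no such loss, and we use the following statement, which does not involve arithmeticity. Given pairwise non-conjugate maximal lattices $\gL_1,\dots,\gL_l$, call a finite index subgroup of $\gL_i$ \emph{generic} if it is a maximal subgroup of $\gL_i$, is not normal, and lies in no conjugate of any of $\gL_1,\dots,\gL_l$ other than $\gL_i$.

\begin{thm}\label{thm:generic}
At most $(n/2e)^{\mu(\gL_i)n}e^{O(\sqrt n)}$ subgroups of index $n$ in $\gL_i$ fail to be generic.
\end{thm}

Theorem \ref{thm:cusps} needs a different argument. Subgroups with many cusps are extremely rare among all subgroups of the same index, so the error terms above are too large for them. In Section \ref{sec:cusps} we compare the covers of the other maximal orbifolds directly with triangulations.

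All these arguments are two-dimensional. We do not settle whether the analogue of $\lim\log\AL_H(x)/(x\log x)$ exists for $\mathrm{PSO}(d,1)$ with $d\ge3$.

\section{Subgroups of a fixed lattice and characters of symmetric groups}\label{sec:fixed}

Let $a_n(\gL)$ and $s_n(\gL)$ be the numbers of subgroups of $\gL$ of index $n$ and of index at most $n$. Given an integer $L\geq 1$, we write $u_n\approx\beta(n)$ if $u_n/\beta(n)$ has a complete asymptotic expansion $1+c_1n^{-1/L}+c_2n^{-2/L}+\cdots$. By \cite{Mu} we have, with $L=m$,
\begin{equation}\label{eq:tau}
\tau_m(n)\approx K_m\Big(\frac ne\Big)^{n(1-1/m)}\exp\Big(\sum_{d\mid m,\ d<m}\frac{n^{d/m}}d\Big),
\end{equation}
where $K_m=m^{-1/2}$ for odd $m$ and $K_m=m^{-1/2}e^{-1/(2m)}$ for even $m$.

Let $\chi_\lambda\in\Irr(S_n)$ correspond to the partition $\lambda$, and let $\lambda'$ be the conjugate partition, so that $\chi_{\lambda'}=\mathrm{sgn}\cdot\chi_\lambda$. Write $[\chi]_m$ for the mean of $\chi$ over the solutions of $\sigma^m=1$. If $m\mid n$, write $C_m$ for the class of cycle type $(m^{n/m})$. We use four known facts, in which $m,K,\epsilon,t$ and $\nu$ are fixed.
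\begin{enumerate}
\item[(a)] If $\epsilon>0$ and $n$ is large, then $|[\chi]_m|\le\chi(1)^{1/m+\epsilon}$ for all $\chi\in\Irr(S_n)$ \cite[Theorem B(ii)]{MSP}.
\item[(b)] $|\chi(C_m)|=O\big(n^{1/2}\chi(1)^{1/m}\big)$ uniformly in $\chi\in\Irr(S_n)$ \cite{FL}.
\item[(c)] For $t>0$, the sum of $\chi_\lambda(1)^{-t}$ over all $\lambda$ with $\lambda_1,\lambda_1'\le n-K$ is $O(n^{-Kt})$ (\cite[Proposition 4.2]{Ga}; see also \cite{LS}).
\item[(d)] Let $\nu$ be a partition of $w$, and let $X_d(\sigma)$ be the number of $d$-cycles of $\sigma$. For large $n$, the character $\chi_{(n-w,\nu)}$ is a polynomial in the $X_d$ which does not depend on $n$. Its weighted degree is $w$, where $X_d$ has weight $d$, and its value at $1$ is a polynomial in $n$ of degree exactly $w$ \cite[\S I.7]{Mac}.
\end{enumerate}

The following lemma allows us to restrict to transitive actions.

\begin{lem}\label{lem:bender}
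Suppose that $\sum_{n\ge0}b_nz^n=\exp\big(\sum_{n\ge1}u_nz^n\big)$ formally and that $b_n\approx\beta(n)$. Suppose that $\log\beta(n)-\rho n\log n$ is a linear combination of $\log n$ and the powers $n^{i/L}$, $0\le i\le L$, where $\rho L$ is a positive integer. Then $u_n\approx\beta(n)$ and $\sum_{m\le n}u_m\approx\beta(n)$.
\end{lem}

\begin{proof}
For fixed $j$, the ratio $\beta(n-j)/\beta(n)$ has order $n^{-\rho j}$ and an expansion in powers of $n^{-1/L}$. Fix $K\geq1$, and choose $K'\ge K+1/\rho$ such that $\log\beta$ is convex on $[K',\infty)$. Then $\beta(j)\beta(n-j)\le\beta(K')\beta(n-K')$ for $K'\le j\le n-K'$. Hence
$$
b_{n-1}=o(b_n)\qquad\text{and}\qquad\sum_{j=K}^{n-K}|b_jb_{n-j}|=O(b_{n-K}).
$$
Under these two conditions, Bender's theorem \cite{Ben} gives
$$
u_n=\sum_{j<K}d_jb_{n-j}+O(b_{n-K}),\qquad\text{where }\sum d_jz^j=\Big(\sum b_jz^j\Big)^{-1}.
$$
As $d_0=1$ and $K$ is arbitrary, $u_n\approx\beta(n)$. The second claim follows, since $\sum_{m\le n-K}|u_m|=O(n^{1-\rho K}\beta(n))$.
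\end{proof}

The next proposition and its method of proof are due in substance to \cite[Theorem A]{MSP}. We include the derivation because we need the exact leading term, in which our powers of $n$ and $2\pi$ differ from those printed in the arXiv version of that paper.

\begin{prop}\label{prop:all}
Let $\gL<H$ be a lattice, and let $L$ be the least common multiple of the orders of its cone points ($L=1$ if there are none). Then $a_n(\gL)/n\approx F_\gL(n)$ and $\sum_{m\le n}a_m(\gL)/m\approx F_\gL(n)$. Both $F_\gL(n)$ and $s_n(\gL)$ are of the form $(n/e)^{\mu(\gL)n}e^{O(\sqrt n)}$.
\end{prop}

\begin{proof}
Put $b_n=|\Hom(\gL,S_n)|/n!$ and
$$
\mu=\mu(\gL)=2h-2+s+\sum_i(1-1/m_i).
$$
Decomposing an action into orbits gives $\sum b_nz^n=\exp\big(\sum a_n(\gL)z^n/n\big)$. By \eqref{eq:tau} and Stirling's formula, $F_\gL\approx\beta$ for a function $\beta(n)=(n/e)^{\mu n}e^{O(\sqrt n)}$ as in Lemma \ref{lem:bender}. So it suffices to show that $b_n\approx F_\gL(n)$.

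If $s\ge1$, then $\gL$ is the free product of a free group of rank $2h+s-1$ and cyclic groups of orders $m_i$, and $b_n=F_\gL(n)$. If $s=0$, the Frobenius--Hurwitz formula (see \cite[\S3]{LS}) reads
$$
b_n=\frac{F_\gL(n)}{\delta}\sum_{\chi\in\Irr(S_n)}\frac{[\chi]_{m_1}\cdots[\chi]_{m_r}}{\chi(1)^{2h-2+r}}.
$$
By (a), each term is at most $\chi(1)^{-\mu/2}$ in absolute value when $n$ is large. By (c), the partitions with $\lambda_1,\lambda'_1\le n-K$ contribute $O(n^{-K\mu/2})$. It remains to expand the terms of $\lambda=(n-w,\nu)$ and of $\lambda'$ for each fixed $\nu$.

The mean of $\prod_{d\mid m}\binom{X_d}{j_d}$ over the solutions of $\sigma^m=1$ is
\begin{equation}\label{eq:moment}
\frac{n!}{(n-J)!\,\prod d^{j_d}j_d!}\cdot\frac{\tau_m(n-J)}{\tau_m(n)},\qquad J=\sum dj_d.
\end{equation}
By (d) and \eqref{eq:tau}, the term of $\lambda$ therefore has an expansion in powers of $n^{-1/L}$. It equals $1$ if $w=0$, and otherwise tends to $0$ by the bound above. If all the $m_i$ are odd, the permutations involved are even, so $\lambda'$ contributes the same as $\lambda$. This accounts for $\delta=2$.

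Suppose that some $m=m_i$ is even. To compute $[\chi_{\lambda'}]_m$ we replace $\tau_m(n-J)$ in \eqref{eq:moment} by $\pm\tau^-_m(n-J)$, where $\tau_m^-(n)=\sum_{\sigma^m=1}\mathrm{sgn}(\sigma)$. We have
$$
\sum_n\tau_m^-(n)\frac{z^n}{n!}=\exp\Big(\sum_{d\mid m}(-1)^{d-1}\frac{z^d}d\Big).
$$
The numbers $z$ and $-z^m$ are never both positive. So on the circle $|z|=R=n^{1/m}$ the real part of the exponent is at most $\sum_{d\mid m}R^d/d-\kappa R$, for some $\kappa=\kappa(m)>0$. Cauchy's estimate and \eqref{eq:tau} give $\tau_m^-(n)/\tau_m(n)=O(\sqrt n\,e^{-\kappa R})$. Hence the term of $\lambda'$ decays faster than any power of $n$. This accounts for $\delta=1$.
\end{proof}

We also need a torsion-free version. Recall that $\mu(\Delta_7)=\frac1{42}$ and $\mu(\Delta_8)=\frac1{24}$.

\begin{prop}\label{prop:torsionfree}
Let $(q,\ell)$ be $(7,84)$ or $(8,48)$, and let $t_j$ be the number of torsion-free subgroups of $\Delta_q$ of index $\ell j$, that is, of genus $j+1$. Then, with an expansion in powers of $1/j$,
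$$
\frac{t_j}{\ell j}\approx\frac{\sqrt{6q}}{\pi\ell j}\Big(\frac{\ell j}{e}\Big)^{2j}.
$$
\end{prop}

\begin{proof}
Put $n=\ell j$ and $\mu=2/\ell$. An action of $\Delta_q$ has torsion-free stabilizers exactly when the three standard generators are sent into $C_2$, $C_3$ and $C_q$. All its orbits then have size divisible by $\ell$. If $n!\,b_j$ is the number of such actions on $n$ points, we get $\sum b_jz^j=\exp\big(\sum t_jz^j/(\ell j)\big)$ and
$$
b_j=\frac{|C_2||C_3||C_q|}{(n!)^2}\sum_{\chi\in\Irr(S_n)}\frac{\chi(C_2)\chi(C_3)\chi(C_q)}{\chi(1)}.
$$
Since $\ell\mid n$, the three classes consist of even permutations, so $\lambda$ and $\lambda'$ contribute equally. By (b) and (c), the partitions with $\lambda_1,\lambda_1'\le n-K$ contribute $O(n^{3/2-K\mu})$. By (d), the term of $(n-w,\nu)$ is a rational function of $n$ of degree at most $w(\frac12+\frac13+\frac1q-1)=-w\mu$, so it is $O(1/n)$ if $w\geq1$. Thus the sum is $\approx2$.

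Finally, $|C_m|=n!/\big(m^{n/m}(n/m)!\big)\approx\sqrt m\,(n/e)^{n-n/m}$. Therefore $b_j\approx\frac{\sqrt{6q}}{\pi n}(n/e)^{2j}$, and Lemma \ref{lem:bender} applies with $\rho=2$ and $L=1$.
\end{proof}

\section{Counting exceptional subgroups}\label{sec:exceptional}

In this section we discard the maximal lattices of large covolume and prove Theorem \ref{thm:generic}. We rely on the following two estimates.

\begin{thm}[{\cite[Theorems 1.6, 1.7 and \S5.3]{BGLS}}]\label{thm:BGLS}\leavevmode
\begin{enumerate}
\item[(i)] The maximal arithmetic lattices in $H$ of covolume at most $x$ form at most $e^{O(\log^2x)}$ conjugacy classes.
\item[(ii)] There is an absolute constant $c\ge1$ such that $s_n(\gL)\le(cn)^{\mu(\gL)n}$ for all lattices $\gL<H$ and all $n\geq1$.
\end{enumerate}
\end{thm}

The letter $c$ denotes this constant from now on.

\begin{lem}\label{lem:large}
Fix $v>0$. The lattices of covolume at most $x$ which lie in a maximal arithmetic lattice of covolume at least $v$ form at most $(x/ev)^{x/2\pi}e^{O(\sqrt x)}$ conjugacy classes.
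\end{lem}

\begin{proof}
A maximal arithmetic lattice $\gL$ of covolume $y\in[v,x]$ contributes at most $s_n(\gL)$ classes, where $n=\lfloor x/y\rfloor$. Note that $\mu(\gL)n\le x/2\pi$. If $y\ge ecv$, then $s_n(\gL)\le(cx/y)^{x/2\pi}\le(x/ev)^{x/2\pi}$, and there are at most $e^{O(\log^2x)}$ such $\gL$ up to conjugacy. There are only finitely many classes with $v\le y<ecv$, and Proposition \ref{prop:all} gives the required bound for each of them.
\end{proof}

Liebeck and Shalev \cite{LS} showed that almost all subgroups of index $n$ in a Fuchsian group are maximal. We need this in the following form.

\begin{lem}\label{lem:nonmaximal}
Fix a lattice $\gL$ and put $\mu=\mu(\gL)$. At most $(n/2e)^{\mu n}e^{O(\sqrt n)}$ subgroups of index $n$ in $\gL$ are not maximal.
\end{lem}

\begin{proof}
Such a subgroup has index $n/d$ in a subgroup $\gL'$ of index $d$, where $2\le d\le n/2$ and $\mu(\gL')=d\mu$. Put $D=2ec$. There are finitely many $\gL'$ with $d\le D$. By Proposition \ref{prop:all}, each contributes at most $(n/de)^{\mu n}e^{O(\sqrt n)}$ subgroups.

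By Theorem \ref{thm:BGLS}(ii), a given $d\in[D,n/2]$ contributes at most $(cd)^{\mu d}(cn/d)^{\mu n}$. The logarithm of this expression is convex in $d$, so its maximum is at an endpoint. At $d=D$ the value is $O\big((n/2e)^{\mu n}\big)$, and at $d=n/2$ it is $n^{\mu n/2}e^{O(n)}$. Summing over $d$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:intersections}
Fix lattices $\gL,\gL'<H$. At most $e^{O(n)}$ subgroups of index $n$ in $\gL$ have the form $\gL\cap\eta\gL'\eta^{-1}$ with $\eta\in H$.
\end{lem}

\begin{proof}
Fix hyperbolic elements $\alpha,\beta\in\gL$ with distinct axes, and a point $o$ on the axis of $\alpha$. If $\G=\gL\cap\eta\gL'\eta^{-1}$ has index $n$, then $\alpha^i,\beta^j\in\G$ for some $1\le i,j\le n$. The elements $\alpha'=\eta^{-1}\alpha^i\eta$ and $\beta'=\eta^{-1}\beta^j\eta$ belong to $\gL'$ and move the point $o'=\eta^{-1}o$ by $O(n)$.

The image of $o'$ in $\gL'\backslash\BH^2$ lies on a closed geodesic of length $O(n)$. No closed geodesic stays inside a cusp, so all of them meet a fixed compact set. After multiplying $\eta$ on the right by an element of $\gL'$, which does not change $\G$, we may therefore assume that $d(o,o')=O(n)$. Then $\alpha'$ and $\beta'$ move $o$ by $O(n)$. Since balls grow exponentially and $\gL'$ is discrete, there are at most $e^{O(n)}$ possibilities for $(i,j,\alpha',\beta')$. This quadruple determines $\eta$, because only the identity of $H$ commutes with both $\alpha^i$ and $\beta^j$.
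\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
By Lemma \ref{lem:nonmaximal} we need only consider maximal subgroups $\G$ of $\gL_i$. If $\G$ is normal, it is the kernel of a homomorphism onto $\BZ/n\BZ$, and there are $n^{O(1)}$ of these. If $\G\le\eta\gL_j\eta^{-1}\ne\gL_i$, then $\gL_i\cap\eta\gL_j\eta^{-1}$ is a proper subgroup of $\gL_i$, as $\gL_i$ is a maximal lattice. It therefore equals $\G$, and Lemma \ref{lem:intersections} applies.
\end{proof}

\begin{cor}\label{cor:classes}
Let $\gL_1,\dots,\gL_l$ be pairwise non-conjugate maximal lattices of covolume $2\pi\mu$. The subgroups of index $n$ in $\gL_1,\dots,\gL_l$ form
$$
\frac1n\sum_{i=1}^la_n(\gL_i)+O\Big(\Big(\frac n{2e}\Big)^{\mu n}e^{O(\sqrt n)}\Big)
$$
conjugacy classes in $H$. The same holds if only torsion-free subgroups are counted throughout.
\end{cor}

\begin{proof}
Let $\G\le\gL_i$ be generic of index $n$, and suppose that $\eta^{-1}\G\eta\le\gL_j$. Then $\eta\gL_j\eta^{-1}=\gL_i$, so $j=i$ and $\eta\in N_H(\gL_i)=\gL_i$. Being maximal and not normal, $\G$ is its own normalizer in $\gL_i$. So its $H$-conjugacy class is counted exactly $n$ times in $\sum_i a_n(\gL_i)$. The non-generic subgroups, and hence also their classes, are bounded by Theorem \ref{thm:generic}.
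\end{proof}

\section{Uniform bounds for surfaces with cusps}\label{sec:cusps}

Throughout this section $s\ge1$, $k=2g-2+s$ and $M=\PSL_2(\BZ)$. A lattice has \emph{type} $(g,s)$ if it is torsion-free, of genus $g$, with $s$ cusps. We write $t(\gL)$ for the number of subgroups of type $(g,s)$ in $\gL$. They have index $k/\mu(\gL)$.

A \emph{map} is a closed connected oriented surface glued from polygons. It is \emph{rooted} if an oriented edge is distinguished. Automorphisms preserve the orientation, and so act freely on oriented edges. The group $M$ acts simply transitively on the oriented edges of the Farey tessellation. This gives the standard bijection between subgroups $\G\le M$ of type $(g,s)$ and rooted triangulations of genus $g$ with $s$ vertices. These have $2k$ triangles and $3k$ edges, and the unrooted triangulation has automorphism group $N_M(\G)/\G$. In particular $t(M)=T(g,s)$.

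By Helling's theorem \cite{He}, every maximal non-uniform arithmetic lattice is conjugate to one of the groups $\G_0(N)^+<\PGL_2(\BQ)$ with $N$ squarefree. These are obtained by adjoining the Atkin--Lehner involutions to $\G_0(N)$. Each has one cusp, and
$$
\mu(\G_0(N)^+)=\frac16\prod_{p\mid N}\frac{p+1}2\ge\frac{\sqrt N}6.
$$
Let $\mathcal L$ consist of these groups for $N>1$, together with the stabilizers in $M$ of the points of $\BP^1(\BF_p)$ for all primes $p$. Every $\gL\in\mathcal L$ has $\mu(\gL)\ge\frac14$, and only $O(k^2)$ of them have $\mu(\gL)\le k$. The aim of this section is the following result.

\begin{thm}\label{thm:uniform}
There is $\gamma_0>0$ such that for all $(g,s)$ with $k$ sufficiently large:
\begin{enumerate}
\item[(i)] $t(\gL)\le e^{-\gamma_0k}\,T(g,s)$ for every $\gL\in\mathcal L$;
\item[(ii)] at most $e^{-\gamma_0k}\,T(g,s)$ subgroups $\G\le M$ of type $(g,s)$ have $N_M(\G)\ne\G$.
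\end{enumerate}
\end{thm}

For each non-uniform lattice $\gL$, fix a $\gL$-invariant tessellation of $\BH^2$ by finite-sided ideal polygons, whose vertex set is the set of cusps of $\gL$. The convex hull construction of \cite{EP}, applied to an invariant family of horoballs, provides one. Fix also an oriented edge of it. The group $\gL$ acts freely on the oriented edges. A subgroup $\G$ of type $(g,s)$ gives a rooted map of genus $g$ with $s$ vertices, namely the quotient of the tessellation. This rooted map determines $\G$, as the deck group of its universal cover once the vertices are removed.

\subsection{Few cusps}
We count gluings by cutting along a spanning tree, in the spirit of \cite{KM}.

\begin{lem}\label{lem:tree}
For every non-uniform lattice $\gL$, with $n=k/\mu(\gL)$,
$$
t(\gL)\le4^s\binom{6k}{2s-2}\big(e\sqrt n\big)^{6k/n}\Big(\frac ne\Big)^{2g}.
$$
\end{lem}

\begin{proof}
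We may assume that $t(\gL)>0$. Identify each oriented edge with a side of the polygon on its left, and colour it by its $\gL$-orbit. Reversing edges induces an involution on the colours. All the maps in question are glued from the same stock of coloured polygons: an orbit of polygons with stabilizer of order $m$ supplies $n/m$ copies. Each colour appears on $n$ sides. If there are $P$ polygons and $2E$ sides, then $E-P=k$ and $3P\le2E$. So $E\le3k$, and there are at most $6k/n$ colours.

The group of colour-preserving rotations and permutations of the stock has order
$$
W=\prod m^{n/m}(n/m)!\ge(n/e)^P.
$$
A \emph{gluing} is a perfect matching of the sides which pairs each colour with its reverse. Each subgroup arises from $W$ pairs consisting of a gluing and a side of the root colour. Hence $t(\gL)\le nG/W$, where $G$ is the number of connected gluings with $s$ vertices.

In such a gluing choose a spanning tree of the $1$-skeleton. There are at most $\binom{6k}{2s-2}$ possibilities for the set of sides which form the tree. Given this set, consider a colour and its reverse, and suppose that their remaining sides are to form $q$ edges. There are at most $q!$ ways to match them if the two colours differ, and then $q\le n$. There are $(2q)!/(2^qq!)$ ways if they coincide, and then $2q\le n$. Both numbers are at most $e\sqrt n\,(n/e)^q$. So the sides outside the tree can be matched in at most $(e\sqrt n)^{6k/n}(n/e)^{E-s+1}$ ways.

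If $s\geq 2$, the result is the surface cut open along the tree. It has one boundary circle, and the tree is recovered from a non-crossing matching of the $2s-2$ sides on this circle. There are at most $4^{s-1}$ such matchings. Since $E-s+1-P=2g-1$, multiplying these bounds gives the lemma.
\end{proof}

Fix $0<\epsilon\le\frac16$ so small that $4^s\binom{6k}{2s-2}\le e^{k/10}$ whenever $s\le\epsilon k$.

\begin{proof}[Proof of Theorem \ref{thm:uniform} for $s\le\epsilon k$]
Here $2g\ge 5k/6$. Inserting a vertex of degree three into the root triangle shows that $T(g,s)$ is non-decreasing in $s$. The formula
\begin{equation}\label{eq:onevertex}
T(g,1)=\frac{2\,(6g-3)!}{12^g\,g!\,(3g-2)!}
\end{equation}
(see \cite{BV}) therefore gives
$$
T(g,s)\ge(12g/e)^{2g}e^{-o(k)}\ge(5k/e)^{2g}e^{-o(k)}.
$$

For $\gL\in\mathcal L$ we have $n=k/\mu(\gL)\le4k$. If $n\ge\sqrt k$, then Lemma \ref{lem:tree} yields
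$$
t(\gL)/T(g,s)\le e^{k/10+o(k)}(4/5)^{5k/6}\le e^{-k/20}
$$
for large $k$. If $1\le n<\sqrt k$, it yields $t(\gL)/T(g,s)\le e^{O(k)}k^{-g}$. Both estimates are uniform in $\gL$, and (i) follows.

If $N_M(\G)\ne\G$, then $\G$ is normal of prime index $p\le 6k$ in a subgroup $\G'$ of index $6k/p$ in $M$. By Theorem \ref{thm:BGLS}(ii) there are at most $(3ck)^{k/2}$ choices for $\G'$. As $\G'$ is generated by $1+6k/p$ elements, it has at most $p^{1+6k/p}=e^{O(k)}$ normal subgroups of index $p$. The total is at most $e^{O(k)}k^{k/2}$, whereas $T(g,s)\ge e^{-O(k)}k^{5k/6}$. This proves (ii).
\end{proof}

\subsection{Many cusps}
We now exhibit a local pattern which occurs many times in almost every triangulation, but never in those coming from $\mathcal L$. The use of frequent patterns, and of switching them to destroy symmetry, goes back to \cite{BGR,RW} in fixed genus.

We work with the cubic graph dual to a triangulation, which has a cyclic order at each vertex. A \emph{bud} is a vertex carrying a loop. It is dual to a triangle with two sides glued to each other, and the vertex between these sides has degree one. A \emph{sprig} consists of three buds $b_1,b_2,b_3$ and two more vertices $u,w$, where $u$ is adjacent to $b_1,b_2,w$, and $w$ is adjacent to $b_3$. The third edge at $w$ is the \emph{stalk}; it is the only edge leaving the sprig. A sprig has two possible \emph{forms}, according to the cyclic order at $w$.

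Assume that the graph has more than ten vertices. Then distinct sprigs are disjoint and have distinct stalks, for otherwise no edge would leave their union.

\begin{lem}\label{lem:sprigs}
There is $\theta>0$ such that if $s>\epsilon k$, $k$ is large and $j=\lfloor\theta k\rfloor$, then at most $2^{-j}T(g,s)$ of the rooted triangulations have $j$ or fewer sprigs.
\end{lem}

\begin{proof}
The bounded ratio lemma of Budzinski and Louf \cite[\S2.1]{BL} states that for each $\epsilon'>0$ there is $C$ such that $T(g,s')\le C\,T(g,s'-1)$ whenever $g/(2g-2+s')\le\frac12-\epsilon'$. For large $k$ it applies to all $s'\ge s$, with $\epsilon'=\epsilon/4$.

Let $B$ be the number to be bounded. In a graph with at most $j$ sprigs choose $j$ of the $3k$ edges. Subdivide each of them, and attach a new sprig by its stalk to each subdividing vertex, keeping the root half-edge. The result is dual to a rooted triangulation of genus $g$ with $s+3j$ vertices.

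No sprig of the new graph contains a subdividing vertex, since it would share its stalk with an inserted sprig. So each sprig is either inserted or old, and there are at most $2j$ of them. Knowing which ones were inserted, we recover the original graph and the chosen edges. Thus
$$
B\binom{3k}j\le4^j\,T(g,s+3j)\le(4C^3)^j\,T(g,s).
$$
As $\binom{3k}j\ge(3/\theta)^j$, any positive $\theta\le\min\{1,\,3/(8C^3)\}$ will do.
\end{proof}

\begin{lem}\label{lem:nosprig}
For $\gL\in\mathcal L$, the number $t(\gL)$ is at most the number of rooted triangulations of genus $g$ with $s$ vertices and no sprig.
\end{lem}

\begin{proof}
First let $\gL$ be the stabilizer of a point of $\BP^1(\BF_p)$. Suppose that the triangulation of $\G\le M$ has a sprig. After a conjugation in $M$, the vertices $u$ and $w$ lift to the Farey triangles $(0,1,\infty)$ and $(-1,0,\infty)$. The three buds then give cusps of width one at $\frac12$, at $2$, and at one of $-\frac12$ and $-2$. So $\G$ contains a generator of the stabilizer in $M$ of each of these cusps. Such a generator fixes exactly one point of $\BP^1(\BF_p)$, the reduction of its cusp. Now $\frac12$ and $2$ have distinct reductions unless $p=3$, and modulo $3$ both $-\frac12$ and $-2$ differ from $2$. Hence $\G$ has no fixed point in $\BP^1(\BF_p)$. This proves the lemma for such $\gL$.

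Now let $\gL=\G_0(N)^+$ with $N>1$. We turn the rooted map of a subgroup of type $(g,s)$ into a triangulation. Visit its polygons one at a time, entering the first through the root. List the sides of each visited polygon counterclockwise from its entry side, and always cross the earliest listed side which leads to a new polygon. Cut each polygon into a fan of triangles by the diagonals from the initial vertex of its entry side.

The resulting rooted triangulation has genus $g$ and $s$ vertices. It determines the subgroup, because the exploration can be replayed on it. Indeed, lifting the steps already made to the fixed tessellation tells us the number of sides of the next polygon, and this number and the entry side identify its fan.

Suppose that this triangulation has a sprig. Then it has a vertex of degree one, and so does the original map. Since $\gL$ has only one cusp, it follows that $\gL$ is transitive on the oriented edges of its tessellation. So all polygons have the same number $m$ of sides and a stabilizer of order $m$, and $\mu(\gL)=\frac12-\frac1m$. As $\mu(\gL)\geq\frac14$, we have $m\ge4$. As $\PGL_2(\BQ)$ has no element of order five, $m\ne5$.

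Since $m\ge4$, every triangle has a diagonal among its sides. The two glued sides of a bud are not diagonals, since a diagonal separates two different triangles. So a bud is an end triangle of its fan, and its neighbour lies in the same fan. Therefore $b_1,u,b_2$ form an entire fan, which forces $m=5$. This contradiction finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform} for $s>\epsilon k$]
Part (i) follows from Lemmas \ref{lem:sprigs} and \ref{lem:nosprig}. For (ii), by Lemma \ref{lem:sprigs} we may restrict to graphs with $q>j$ sprigs. Label the half-edges other than the root; this multiplies all counts by $(6k-1)!$. Reversing the cyclic order at the vertex $w$ of a sprig changes neither $(g,s)$ nor the set of sprigs. These reversals divide the labelled graphs with $q$ sprigs into classes of size $2^q$.

In one such class let $G_0$ be a member whose sprigs all have the same form. An automorphism $\sigma\neq1$ of any member permutes the sprigs, and respects the roles of the three edges at their vertices $w$. So it is also an automorphism of $G_0$, and there are at most $6k$ possibilities for it. It fixes no half-edge, hence no sprig, so it has at most $q/2$ orbits on the sprigs. A member preserved by $\sigma$ has constant form on each orbit. Thus the proportion of members with a non-trivial automorphism is at most $6k\,2^{-q/2}\le 6k\,2^{-j/2}$, which proves (ii).
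\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We recall the beginning of the list of covolumes. Up to conjugacy in $H$, the only lattices of covolume less than $\pi/10$ are $\Delta_7$ and $\Delta_8$, with covolumes $\pi/21$ and $\pi/12$. In particular both are maximal. They are arithmetic, and they are not commensurable \cite{Ta}.

\subsection{The proof of Theorem \ref{thm:family}}
By Borel's finiteness theorem, $v$ is attained and $l$ is finite. The $\gL_i$ are maximal lattices. By the same theorem there is $v'\in(v,2v]$ such that every maximal lattice in $\mathcal F$ not conjugate to some $\gL_i$ has covolume at least $v'$.

Put $n=\lfloor x/v\rfloor$. Every lattice lies in a maximal one, so Lemma \ref{lem:large} and Corollary \ref{cor:classes} give
\begin{equation}\label{eq:family}
\AL_{\mathcal F}(x)=\sum_{i=1}^l\sum_{m\le n}\frac{a_m(\gL_i)}m+O\Big(\Big(\frac x{ev'}\Big)^{x/2\pi}e^{O(\sqrt x)}\Big).
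\end{equation}
By Proposition \ref{prop:all}, the $i$th inner sum is $\approx F_{\gL_i}(n)=(x/ev)^{x/2\pi}e^{O(\sqrt x)}$. The error term is exponentially smaller. \qed

\subsection{The proof of Theorem \ref{thm:lattices}}
Apply \eqref{eq:family} to the family of all arithmetic lattices. Then $l=1$, $\gL_1=\Delta_7$ and $v=\pi/21$. With $L=42$ we obtain
$$
\AL_H(x)\approx\frac{\tau_2(n)\tau_3(n)\tau_7(n)}{(n!)^2}.
$$
Since $K_2K_3K_7=e^{-1/4}/\sqrt{42}$ and $(n!)^2\approx2\pi n(n/e)^{2n}$, the formula follows from \eqref{eq:tau}. In particular $\AL_H(x)=(21x/\pi e)^{x/2\pi}e^{O(\sqrt x)}$.

The number of classes which are not conjugate into $\Delta_7$ is $(12x/\pi e)^{x/2\pi}e^{O(\sqrt x)}$. Here the upper bound is Lemma \ref{lem:large} with $v=\pi/12$, and the lower bound is Theorem \ref{thm:family} for the commensurability class of $\Delta_8$. Dividing gives the last assertion. \qed

\subsection{The proof of Theorem \ref{thm:closed}}
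Put $j=g-1$, so that the surfaces have area $4\pi j$. Let $A_q$ be the number of them which cover $\Delta_q\backslash\BH^2$. Proposition \ref{prop:torsionfree} and the torsion-free case of Corollary \ref{cor:classes} give
$$
A_7\approx\frac{\sqrt{42}}{84\pi j}\Big(\frac{84j}e\Big)^{2j},\qquad A_8\approx\frac{\sqrt{48}}{48\pi j}\Big(\frac{48j}e\Big)^{2j},
$$
with expansions in powers of $1/j$. No surface covers both orbifolds. So Lemma \ref{lem:large} with $v=\pi/10$ yields
$$
\AS(g)=A_7+A_8+O\Big(\Big(\frac{40j}e\Big)^{2j}e^{O(\sqrt j)}\Big).
$$
Hence $\AS(g)\approx A_7$, and the proportion of exceptions is asymptotic to $A_8/A_7\sim\sqrt{7/2}\,(4/7)^{2j}$. \qed

\begin{rem}
The proof of Corollary \ref{cor:classes} shows that a generic subgroup is its own normalizer in $H$. So all but an exponentially small proportion of the closed arithmetic surfaces of genus $g$ have no non-trivial conformal automorphism, and cover $\Delta_7\backslash\BH^2$ in exactly one way.
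\end{rem}

\subsection{The proof of Theorem \ref{thm:cusps}}
We may assume that $k$ is large. Call a subgroup $\G\le M$ of type $(g,s)$ \emph{good} if $N_M(\G)=\G$ and $\G$ has no fixed point in $\BP^1(\BF_p)$ for any prime $p$.

Suppose that $\G$ is good and that $\eta^{-1}\G\eta\le M$ with $\eta\in H$. Then $\eta$ commensurates $M$, so it is represented by a rational matrix of positive determinant. By the elementary divisor theorem, $\eta\in M\,\mathrm{diag}(N,1)\,M$ for some integer $N\ge1$. The group $M\cap\eta M\eta^{-1}$ contains $\G$ and is conjugate in $M$ to $\G_0(N)$, which fixes a point of $\BP^1(\BF_p)$ for each $p\mid N$. Hence $N=1$ and $\eta\in M$. So the $H$-conjugacy class of $\G$ contains exactly $6k$ subgroups of $M$, all of them good.

Every other class of arithmetic lattices of type $(g,s)$ is represented by a subgroup of one of the $O(k^2)$ groups $\gL\in\mathcal L$ with $\mu(\gL)\le k$, or by a subgroup $\G\le M$ with $N_M(\G)\ne\G$. These subgroups include all those of $M$ which have type $(g,s)$ and are not good. By Theorem \ref{thm:uniform} their number is $O\big(k^2e^{-\gamma_0k}T(g,s)\big)$. Therefore
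$$
\AS(g,s)=\frac{T(g,s)}{6k}+O\big(k^2e^{-\gamma_0k}\,T(g,s)\big),
$$
and both assertions follow with $\gamma=\gamma_0/2$. \qed

\end{document}
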